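\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint,a4wide}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title{\sc On the regularity theory for stochastic porous medium and Stefan equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that solutions of the stochastic porous medium equation are locally bounded and locally H\"older continuous in every dimension. The noise may be additive or multiplicative with linear growth, and it may be rough in space. One-dimensional space-time white noise is included, and in that case we obtain the optimal H\"older exponent. We also prove continuity of the temperature in the stochastic Stefan problem. The results follow from a deterministic theory for forcing terms of any order above $-2$. Its main tool is a De Giorgi lemma in which the forcing enters as a tail term.
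\medskip

\noindent Keywords: Stochastic porous medium equation, Stefan problem, space-time white noise, local boundedness, H\"older continuity, De Giorgi lemma.
\medskip

\noindent\textit{2020 Mathematics Subject Classification:} 35B45, 35B65, 35K65, 35R60, 60H15, 80A22.
\end{abstract}

\section{Introduction}
This paper concerns the interior regularity of solutions to
\begin{equation}\label{spde}
dv=\Delta\phi(v)\,dt+g\,dW\quad\text{in }D\times(0,T),
\end{equation}
where $D\subset\R^n$ is open, $\phi$ is nondecreasing and $W$ is a Wiener process that may be rough in space. Typically $g=\sigma(v)$, but only the size of $g$ will matter. The choice
\begin{equation}\label{power}
\phi(v)=|v|^{m-1}v,\quad m>0,
\end{equation}
gives the porous medium equation for $m>1$ and the fast diffusion equation for $m<1$. The choice
\begin{equation}\label{stefan}
\phi(v)=\max\{v-1,0\}+\min\{v,0\}
\end{equation}
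gives the two-phase Stefan problem, with enthalpy $v$ and temperature $\phi(v)$.

We begin with earlier work. Without noise, H\"older continuity for \eqref{power} is due to Caffarelli-Friedman \cite{CF} and DiBenedetto-Friedman \cite{DF}; see Liao \cite{L} for signed solutions and all $m>0$. Continuity of the temperature for \eqref{stefan} was proved by Caffarelli-Evans \cite{CE} and DiBenedetto \cite{DB82}, and quantified by Baroni-Kuusi-Urbano \cite{BKU}. More general nonlinearities are treated by DiBenedetto-Vespri \cite{DV} and Gianazza-Liao \cite{GL}, and measure data by B\"ogelein-Duzaar-Gianazza \cite{BDG}. Cassanello-Henriques-Kurki Sch\"atzler-Liao \cite{CHKL} recently showed that bounded solutions of related doubly nonlinear equations can be discontinuous.

For \eqref{spde}, existence theory can be found in Barbu-Da Prato \cite{BD}, Barbu-Da Prato-R\"ockner \cite{BDR} and, for space-time white noise, Dareiotis-Gerencs\'er-Gess \cite{DGG}. H\"older continuity is known for the stochastic heat equation, see Sanz-Sol\'e-Sarr\`a \cite{SS}. It is also known for uniformly parabolic equations, see Debussche-de Moor-Hofmanov\'a \cite{DDH} and Hsu-Wang-Wang \cite{HWW} for coloured noise and Otto-Weber \cite{OW} for additive white noise with $n=1$.

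Less is known in the degenerate case. Gess \cite{G} proved continuity for linear multiplicative noise with smooth modes, which can be removed by a change of unknown. Dareiotis-Gess \cite{DG} obtained supremum bounds for coloured noise, and Bruno-Gess-Weber \cite{BGW} obtained optimal Sobolev regularity. As far as we know, continuity has remained open for the stochastic porous medium and Stefan equations with $n\ge2$, even for smooth additive noise, and for white noise with $n=1$.

We prove the following results. No sign condition is imposed on $v$.
\begin{itemize}
\item Local boundedness and H\"older continuity of every solution in $L^{m+1}_{\loc}$ of the stochastic porous medium equation with $|g|\le C(1+|v|)$ (Theorems \ref{sbound} and \ref{scont}). The noise may have any bounded covariance, or covariance $|x-y|^{-\nu}$ with $0<\nu<\min\{2,n\}$, or be white if $n=1$. The restrictions $\nu<2$ and $n=1$ are necessary (Remark \ref{optimal}). Locally bounded solutions of the fast diffusion equation are covered as well.
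\item Continuity of the temperature in the stochastic Stefan problem, for the same noises and $g$ of sublinear growth (Theorems \ref{sbound} and \ref{scont}).
\item The optimal exponent for white noise (Theorem \ref{sharp}). The function $|v|^{(m-1)/2}v$ is H\"older continuous in the parabolic metric with every exponent below $\frac12$, just like the solution of the stochastic heat equation.
\item A deterministic characterization (Theorem \ref{holder}). For \eqref{power}, a locally bounded solution of $\partial_tv-\Delta\phi(v)=f$ is locally H\"older continuous if and only if locally $f=\partial_tZ-\Delta Y$ with H\"older continuous $Y$ and $Z$.
\end{itemize}

Our approach resembles the work of Garain-Kinnunen \cite{GK} on mixed local and nonlocal equations. There the second order term supplies the coercivity. The other term is smaller by a power of the radius, and it is carried through De Giorgi's scheme as an additive tail. Here the forcing enters in a similar way, through the quantity $F$ in \eqref{tail}. The difficulty is that $v$ need not have a weak gradient, so the equation cannot be tested with truncations. We therefore perform each step of the De Giorgi iteration on a different solution of the unforced equation (Lemma \ref{DG}). This needs no modulus of continuity for the unforced equation. For that reason it applies to the Stefan problem, where the known logarithmic modulus is too weak for a Campanato argument.

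Several ideas are borrowed. Subtraction of the stochastic convolution is used in \cite{DDH,HWW}. Monotonicity in $H^{-1}$, which goes back to Ole\u{\i}nik's uniqueness proof, is the basis of \cite{OW}. Raising the level along sets that shrink to a point is due to Kilpel\"ainen-Mal\'y \cite{KM}. We do not treat boundary regularity or noise that acts on $\nabla v$.

Section 2 collects definitions and known results, and Section 3 contains the energy estimates. The De Giorgi lemma is proved in Section 4. It yields local boundedness in Section 5 and continuity in Section 6. Section 7 applies these results to \eqref{spde}, and Section 8 determines the H\"older exponent.

\section{Preliminaries}
Throughout, $\phi:\R\to\R$ is nondecreasing, locally H\"older continuous and onto. We write $u=\phi(v)$ and $\bar u=\phi(\bar v)$. For $z_0=(x_0,t_0)$, let $Q_r(z_0)=B_r(x_0)\times(t_0-r^2,t_0)$. H\"older continuity in space-time and the seminorm $[\,\cdot\,]_{\alpha;Q}$ refer to the distance $|x-y|+|t-s|^{1/2}$. Suprema and oscillations are essential ones. The density of a set $E$ in $Q$ is $|E\cap Q|/|Q|$.

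\begin{Definition}
Let $0<\alpha\le1$ and let $Y,Z$ be locally $\alpha$-H\"older continuous. A function $v$ is a solution of
\begin{equation}\label{eq}
\partial_t(v-Z)=\Delta(\phi(v)-Y)
\end{equation}
if $v$ and $\phi(v)$ are locally integrable and \eqref{eq} holds in the sense of distributions. We set
\begin{equation}\label{tail}
F(Q_r)=(3r)^\alpha\big([Y]_{\alpha;Q_r}+[Z]_{\alpha;Q_r}\big).
\end{equation}
\end{Definition}

Both \eqref{eq} and $F$ are invariant under parabolic dilations, and
\begin{equation}\label{Fdecay}
F(Q_\varrho(z))\le(\varrho/r)^\alpha F(Q_r(z_0))\quad\text{if }Q_\varrho(z)\subset Q_r(z_0).
\end{equation}
After subtracting constants, we may assume that $|Y|,|Z|\le F(Q_r)$ in a given cylinder $Q_r$.

For every bounded solution there are $L,\Lambda\ge1$ and $\vartheta\in(0,1]$ such that
\begin{equation}\label{B}
\begin{gathered}
|v|\le L-1,\qquad \phi(-L)+1\le u\le\phi(L)-1,\\
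|\phi(a)-\phi(b)|\le\Lambda|a-b|^\vartheta\quad\text{for }a,b\in[-L,L].
\end{gathered}
\end{equation}
We put $\mu=1+1/\vartheta$. In statements that assume \eqref{B}, constants depend only on $n,\alpha,\vartheta,L,\Lambda$, and exponents only on $n,\alpha,\vartheta$.

For unbounded solutions we assume that, for some $m\ge1$ and all $a,b\in\R$,
\begin{equation}\label{G}
\begin{gathered}
\phi(0)=0,\qquad a\phi(a)\ge\Lambda^{-1}|a|^{m+1}-\Lambda,\\
|\phi(a)-\phi(b)|\le\Lambda(1+|a|+|b|)^{m-1}|a-b|.
\end{gathered}
\end{equation}
This holds for \eqref{power} with $m\ge1$, and for \eqref{stefan} with $m=1$. By Young's inequality it implies
\begin{equation}\label{coercive}
(\phi(a)-\phi(b))(a-b)\ge c|a|^{m+1}-C(1+|b|^{m+1}).
\end{equation}

The Cauchy-Dirichlet problem with smooth data is classical, see \cite{AL}, \cite{Fr} and \cite[Chapter 5]{V}.

\begin{Lemma}\label{dirichlet}
Let $Q=B\times(t_0,t_1)$, where $B$ is a ball, and let $w,P,f\in C^\infty(\overline Q)$. There is a unique $\bar v\in L^\infty(Q)$ with
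\[
\partial_t\bar v-\Delta\bar u=f,\qquad \bar u-P\in L^2(t_0,t_1;H^1_0(B)),\qquad \bar v(\cdot,t_0)=w(\cdot,t_0).
\]
It is the limit of the solutions obtained by replacing $\phi$ with smooth approximations that have positive derivative. If $f=0$, $|w|\le L$ and $\phi(-L)<P<\phi(L)$, then $|\bar v|\le L$.
\end{Lemma}

A solution from Lemma \ref{dirichlet} with $f=0$, or its restriction to a smaller cylinder, will be called a \emph{comparison solution}. In the next lemma, (i) is from \cite{DF,L}, (ii) is from \cite{DV} and (iii) is from \cite{BKU}.

\begin{Lemma}\label{known}
In each of the following cases there is a nondecreasing function $\omega$, depending only on $n$, $\phi$ and $L$, such that every comparison solution in $Q_R$ with $|\bar v|\le L$ satisfies
\begin{equation}\label{modulus}
\osc_{Q_\varrho}\bar u\le\omega(\varrho/R),\quad 0<\varrho\le R.
\end{equation}
\begin{enumerate}
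\item[(i)] For \eqref{power}, $\omega(s)=Cs^{\alpha_0}$ with $\alpha_0=\alpha_0(n,m)>0$.
\item[(ii)] If $\phi$ is locally Lipschitz, then $\omega(s)\to0$ as $s\to0$.
\item[(iii)] For \eqref{stefan}, $\omega(s)=C(\log\frac2s)^{-\alpha_0}$ with $\alpha_0>0$.
\end{enumerate}
\end{Lemma}

We also need two iteration results, see \cite[Chapter I, Lemma 4.1]{DB} and \cite[Lemma 1.1]{GG}.

\begin{Lemma}\label{iteration}
\begin{enumerate}
\item[(i)] If $0\le y_{j+1}\le Ab^jy_j^{1+\sigma}$ with $A,b>1$ and $\sigma>0$, and if $0\le y_0\le A^{-1/\sigma}b^{-1/\sigma^2}$, then $y_j\to0$.
\item[(ii)] If $M\ge0$ is bounded on $[\frac12,\frac34]$ and $M(s)\le\frac12M(s')+A(s'-s)^{-\ell}$ for all $s<s'$, where $A,\ell>0$, then $M(\frac12)\le C(\ell)A$.
\end{enumerate}
\end{Lemma}

Finally, fix a nonnegative $\chi\in C_c^\infty(Q_1(0))$ with integral one, and write $h_\eps(z)=\int h(z+\eps z')\chi(z')\,dz'$. This mollification uses only earlier times. If $h\in L^1(Q_1)$, then $h_\eps$ is smooth on $\overline{Q_{3/4}}$ for small $\eps$.

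\section{Energy estimates}
The first estimate expresses the monotonicity of the equation in $H^{-1}$. It contains no derivatives of $v$.

\begin{Lemma}\label{oleinik}
In Lemma \ref{dirichlet}, assume in addition that $\partial_tw-\Delta P=f$. If $v$ and $u=\phi(v)$ are integrable in $Q$, then
\begin{equation}\label{ol1}
\int_Q(\bar u-P)(\bar v-w)\,dz\le0
\end{equation}
and
\begin{equation}\label{ol2}
\int_Q(\bar u-u)(\bar v-v)\,dz\le\int_Q\big(|\bar u-P||w-v|+|P-u||\bar v-v|\big)\,dz.
\end{equation}
\end{Lemma}

\begin{proof}
Let $I(t)=\int_{t_0}^t(\bar u-P)\,ds\in H^1_0(B)$. Integration of the equation in time gives $\bar v-w=\Delta I$. The integral in \eqref{ol1} therefore equals
\[
-\int_Q\nabla\partial_tI\cdot\nabla I\,dz=-\frac12\int_B|\nabla I(t_1)|^2\,dx\le0.
\]
Then \eqref{ol2} follows from the identity
\[
(\bar u-u)(\bar v-v)=(\bar u-P)(\bar v-w)+(\bar u-P)(w-v)+(P-u)(\bar v-v).\qedhere
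\]
\end{proof}

\begin{Lemma}\label{compare}
Let $v$ be a solution of \eqref{eq} in $Q_r$ that satisfies \eqref{B}. Assume that $F(Q_r)\le\delta$ with $0<\delta\le\frac12$. Then there is a comparison solution $\bar v$ in $Q_{r/2}$ with $|\bar v|\le L$ and
\[
\fint_{Q_{r/2}}|u-\bar u|^\mu\,dz\le C\delta.
\]
\end{Lemma}

\begin{proof}
We may assume that $r=1$ and $|Y|,|Z|\le\delta$. The functions $w=(v-Z)_\eps$ and $P=(u-Y)_\eps$ satisfy $\partial_tw=\Delta P$. For small $\eps$,
\[
\int_{Q_{1/2}}\big(|w-v|+|P-u|\big)\,dz\le C\delta.
\]
Let $\bar v$ be given by Lemma \ref{dirichlet} in $Q_{1/2}$ with $f=0$. By \eqref{B} we have $|w|\le L$ and $\phi(-L)<P<\phi(L)$, so that $|\bar v|\le L$. The H\"older condition in \eqref{B} gives $|u-\bar u|^\mu\le\Lambda^{1/\vartheta}(\bar u-u)(\bar v-v)$. The claim now follows from \eqref{ol2}.
\end{proof}

\section{De Giorgi lemma}
The statements in this section are upper bounds. The corresponding lower bounds follow by passing to $-v$ and $-\phi(-\,\cdot\,)$. We start with the unforced equation, where the point is that the critical density is a power of $\eps$.

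\begin{Lemma}\label{DG0}
Let $\phi$ satisfy the H\"older condition in \eqref{B}, and let $\bar v$ be a comparison solution in $Q_r$ with $|\bar v|\le L$. There are $c_0\in(0,1)$ and $\kappa_0>0$ with the following property. If $k\in\R$, $0<\eps\le1$ and $\{\bar u>k\}$ has density at most $c_0\eps^{\kappa_0}$ in $Q_r$, then $\bar u\le k+\eps$ in $Q_{r/2}$.
\end{Lemma}

\begin{proof}
Let $r=1$. The hypothesis forces $k\ge\phi(-L)$. For $l\ge k$, set $H_l(a)=\int_{-L}^a(\phi(b)-l)_+\,db$. By the H\"older condition, $\phi$ takes an interval of length at least $c(\bar u-l)^{1/\vartheta}$ to rise from $(l+\bar u)/2$ to $\bar u$. Hence
\[
c(\bar u-l)_+^\mu\le H_l(\bar v)\le2L(\bar u-l)_+.
\]
Let $r_j=\frac12+2^{-j-1}$, $k_j=k+(1-2^{-j})\eps$, $d_j=k_{j+1}-k_j$ and $y_j=|\{\bar u>k_j\}\cap Q_{r_j}|$. Choose cutoff functions $0\le\xi_j\le1$ that equal one in $Q_{r_{j+1}}$, vanish on the parabolic boundary of $Q_{r_j}$ and satisfy $|\nabla\xi_j|^2+|\partial_t\xi_j|\le C4^j$. Testing with $(\bar u-k_j)_+\xi_j^2$ and using the chain rule in \cite[Lemma 1.5]{AL}, we obtain
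\[
\sup_t\int_{B_{r_j}}H_{k_j}(\bar v)\xi_j^2\,dx+\int_{Q_{r_j}}|\nabla((\bar u-k_j)_+\xi_j)|^2\,dz\le C4^jy_j.
\]
Let $E_j(t)$ be the time slice of $\{\bar u>k_{j+1}\}\cap Q_{r_{j+1}}$, and let $\sigma=1/(n+1)$. The first term on the left and the embedding $H^1_0(B_1)\subset L^{2/(1-\sigma)}(B_1)$ give, respectively,
\[
\sup_t|E_j(t)|\le C4^jd_j^{-\mu}y_j,\qquad \int|E_j(t)|^{1-\sigma}\,dt\le C4^jd_j^{-2}y_j.
\]
Thus $y_{j+1}\le Cb^j\eps^{-\mu\sigma-2}y_j^{1+\sigma}$ for some $b>1$. Lemma \ref{iteration}(i) gives the claim with $\kappa_0=\mu+2/\sigma$.
\end{proof}

The next lemma is the main tool of the paper.

\begin{Lemma}\label{DG}
Let $v$ be a solution of \eqref{eq} in $Q_r$ that satisfies \eqref{B}. There are $c_1,\kappa>0$ such that, if $k\in\R$, $0<\eps\le1$ and
\begin{equation}\label{DGhyp}
\frac{|\{u>k\}\cap Q_r|}{|Q_r|}+F(Q_r)\le c_1\eps^\kappa,
\end{equation}
then $u\le k+\eps$ almost everywhere in $Q_{r/2}$.
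\end{Lemma}

\begin{proof}
Set $\kappa=\mu+\kappa_0$ and fix $\lambda\in(0,\frac14]$ with $\lambda^\alpha\le2^{-\kappa}$. Let $z\in Q_{r/2}$. The cylinders below have vertex $z$. For $j=0,1,2,\dots$, define
\[
r_j=\tfrac12\lambda^jr,\qquad \eps_j=\tfrac162^{-j}\eps,\qquad k_0=k,\qquad k_{j+1}=k_j+3\eps_j,
\]
so that $k_j$ increases to $k+\eps$.

\textbf{Step 1.} By \eqref{Fdecay} and \eqref{DGhyp}, we have $F(Q_{r_j})\le c_1(6\eps_j)^\kappa$. Let $\bar v_j$ be the comparison solution in $Q_{r_j/2}$ given by Lemma \ref{compare}. Denote by $b_j$ the density of $\{|u-\bar u_j|>\eps_j\}$ in $Q_{r_j/2}$. Chebyshev's inequality gives $b_j\le Cc_1\eps_j^{\kappa_0}$. If $c_1$ is small, then
\begin{equation}\label{bj}
\lambda^{-n-2}b_j\le\tfrac12c_0\eps_{j+1}^{\kappa_0}\quad\text{for every }j.
\end{equation}

\textbf{Step 2.} Let $a_j$ be the density of $\{u>k_j\}$ in $Q_{r_j/2}$. We claim that
\begin{equation}\label{aj}
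a_j\le\tfrac12c_0\eps_j^{\kappa_0}.
\end{equation}
For $j=0$ this follows from \eqref{DGhyp} if $c_1$ is small. Suppose that it holds for $j$. Then the density of $\{\bar u_j>k_j+\eps_j\}$ in $Q_{r_j/2}$ is at most $a_j+b_j\le c_0\eps_j^{\kappa_0}$. Lemma \ref{DG0} gives $\bar u_j\le k_j+2\eps_j$ in $Q_{r_j/4}$, which contains $Q_{r_{j+1}/2}$. In the latter cylinder, $u>k_{j+1}$ therefore implies $|u-\bar u_j|>\eps_j$. Hence $a_{j+1}\le\lambda^{-n-2}b_j$, and \eqref{bj} gives \eqref{aj} for $j+1$.

By \eqref{aj}, the density of $\{u>k+\eps\}$ in $Q_{r_j/2}(z)$ tends to zero for every $z$. The Lebesgue density theorem for parabolic cylinders completes the proof.
\end{proof}

\section{Local boundedness}
The linear dependence on $F$ in the following estimate will allow noise coefficients of linear growth.

\begin{Theorem}[\textbf{Local boundedness}]\label{bound}
Assume \eqref{G}, and let $v\in L^{m+1}(Q_r)$ be a solution of \eqref{eq}. There is a constant $C=C(n,m,\alpha,\Lambda)$ such that
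\begin{equation}\label{supest}
\sup_{Q_{r/2}}|v|\le C\bigg(1+\Big(\fint_{Q_r}|v|^{m+1}\,dz\Big)^{1/2}+F(Q_r)\bigg).
\end{equation}
\end{Theorem}

\begin{proof}
Let $r=1$, and denote the expression in parentheses in \eqref{supest} by $A$.

\textbf{Step 1.} Suppose that $v$ is bounded in $Q_{3/4}$. In this step only the values in $Q_{3/4}$ are used. Let $\frac12\le s<s'\le\frac34$, $\varrho=s'-s$ and $M=\sup_{Q_{s'}}|v|$. Assume that
\begin{equation}\label{Mlarge}
M\ge C_*\varrho^{-(n+2)/2}A,
\end{equation}
where $C_*\ge1$ will be large. For $(x_0,t_0)\in Q_s$, the function
\[
\tilde v(x,t)=M^{-1}v(x_0+\varrho x,t_0+M^{1-m}\varrho^2t)
\]
solves \eqref{eq} in $Q_1$. Its nonlinearity is $\tilde\phi(a)=M^{-m}\phi(Ma)$, and its forcing is given by $M^{-m}Y$ and $M^{-1}Z$ in the new variables. The function $\tilde\phi$ satisfies \eqref{G} with the same constant, and $|\tilde v|\le1$. Hence \eqref{B} holds with $\vartheta=1$ and with constants that depend only on $m$ and $\Lambda$. Moreover,
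\[
\int_{Q_1}|\tilde v|^{m+1}\,dz\le CM^{-2}\varrho^{-n-2}A^2\le CC_*^{-2},\qquad \tilde F(Q_1)\le A/M\le C_*^{-1}.
\]
By \eqref{G}, we have $|\tilde\phi(a)|\le C|a|$ on $[-1,1]$. Also $a\tilde\phi(a)\ge\Lambda^{-1}|a|^{m+1}-\Lambda M^{-m-1}$. For large $C_*$ there is thus $c_2=c_2(m,\Lambda)\in(0,1)$ such that $|\tilde\phi(a)|\ge3c_2$ when $|a|\ge\frac12$.

The density of $\{|\tilde\phi(\tilde v)|>c_2\}$ in $Q_1$ is at most $CC_*^{-2}$. For large $C_*$, Lemma \ref{DG} with $k=\eps=c_2$ and its counterpart from below give $|\tilde\phi(\tilde v)|\le2c_2$ in $Q_{1/2}$. Therefore $|\tilde v|\le\frac12$ there. As $(x_0,t_0)$ was arbitrary, $\sup_{Q_s}|v|\le M/2$. Whether or not \eqref{Mlarge} holds, we conclude that
\[
\sup_{Q_s}|v|\le\frac12\sup_{Q_{s'}}|v|+C_*(s'-s)^{-(n+2)/2}A.
\]
Lemma \ref{iteration}(ii) gives \eqref{supest}.

\textbf{Step 2.} In general, apply Lemma \ref{dirichlet} in $Q_{3/4}$ with $w=v_\eps$, $P=u_\eps$ and $f=\partial_tZ_\eps-\Delta Y_\eps$. The resulting function $\bar v^\eps$ is a bounded solution of \eqref{eq} with forcing $Y_\eps,Z_\eps$. By \eqref{ol1}, \eqref{G} and Young's inequality,
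\[
\int_{Q_{3/4}}|\bar v^\eps|^{m+1}\,dz\le CA^2.
\]
Mollification does not increase H\"older seminorms, so Step 1 gives $|\bar v^\eps|\le CA$ in $Q_{1/2}$.

Now $v_\eps\to v$ in $L^{m+1}$ and $u_\eps\to u$ in $L^{(m+1)/m}$. By \eqref{ol2}, the nonnegative function $(\bar u^\eps-u)(\bar v^\eps-v)$ tends to zero in $L^1(Q_{3/4})$. Since $\phi$ is continuous and monotone, $\bar u^\eps\to u$ almost everywhere along a subsequence. Thus $|u|\le CA^m$ in $Q_{1/2}$, and \eqref{G} gives $|v|\le CA$.
\end{proof}

\section{Oscillation estimates}
Both continuity results of this section follow from Lemma \ref{osclemma} below.

\begin{Theorem}[\textbf{H\"older continuity}]\label{holder}
Let $\phi$ be given by \eqref{power}. Assume that $v\in L^\infty_{\loc}$, or that $m\ge1$ and $v\in L^{m+1}_{\loc}$. Then $v$ has a locally H\"older continuous representative if and only if the distribution $\partial_tv-\Delta\phi(v)$ is locally of the form $\partial_tZ-\Delta Y$ with H\"older continuous $Y$ and $Z$. If these have exponent $\alpha$, the exponent of $v$ can be chosen to depend only on $n,m,\alpha$.
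\end{Theorem}

\begin{Theorem}[\textbf{Continuity of the temperature}]\label{temp}
Let $\phi$ be locally Lipschitz, and let $v$ be a locally bounded solution of \eqref{eq}. Then $\phi(v)$ has a continuous representative. For \eqref{stefan}, it has locally a modulus of continuity of the form $C|\log\varrho|^{-\alpha_0}$.
\end{Theorem}

\begin{Lemma}\label{osclemma}
Let $v$ be a solution of \eqref{eq} in $Q_r$ that satisfies \eqref{B} and $F(Q_r)\le\frac12$. Assume that \eqref{modulus} holds for all comparison solutions with $|\bar v|\le L$. Then there are $\tau,s_0\in(0,1)$ such that
\[
\osc_{Q_{sr}}u\le\omega(4s^\tau)+Cs^\tau,\quad 0<s\le s_0.
\]
\end{Lemma}

\begin{proof}
Let $r=1$, and choose $\tau>0$ such that $\tau(n+2+\alpha)\le\alpha/2$ and $\tau(\mu+\kappa)\le\alpha/2$. Put $R=s^{1-\tau}$. For small $s$ we have $2s\le R/2$. Lemma \ref{compare} in $Q_R$, with $\delta=R^\alpha/2$, gives a comparison solution such that
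\[
\osc_{Q_{2s}}\bar u\le\omega(4s^\tau),\qquad
\fint_{Q_{2s}}|u-\bar u|^\mu\,dz\le C(R/s)^{n+2}R^\alpha\le Cs^{\alpha/2}.
\]
Let $\eps=C_*s^\tau$ with $C_*\ge1$, and let $k=\sup_{Q_{2s}}\bar u+\eps$. For small $s$ we have $\eps\le1$, and then
\[
\frac{|\{u>k\}\cap Q_{2s}|}{|Q_{2s}|}+F(Q_{2s})\le C\eps^{-\mu}s^{\alpha/2}\le CC_*^{-\mu-\kappa}\eps^\kappa.
\]
If $C_*$ is large, Lemma \ref{DG} gives $u\le\sup_{Q_{2s}}\bar u+2\eps$ in $Q_s$. In the same way, $u\ge\inf_{Q_{2s}}\bar u-2\eps$ in $Q_s$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{holder} and \ref{temp}]
Let $v$ solve \eqref{eq}. It is locally bounded, by assumption or by Theorem \ref{bound}. By \eqref{Fdecay}, the condition $F(Q_r)\le\frac12$ holds for small $r$, locally uniformly in the vertex. Lemmas \ref{known} and \ref{osclemma} give the asserted moduli of continuity for $u$. In the case \eqref{power}, $\phi^{-1}$ is locally H\"older continuous, and hence so is $v$. For the converse in Theorem \ref{holder}, take $Z=v$ and $Y=\phi(v)$.
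\end{proof}

\begin{Remark}
A forcing $f$ is admissible whenever $\partial_tZ-\Delta Z=f$ has a H\"older continuous solution. By Duhamel's formula this includes $f=(-\Delta)^s\psi$ with $0<s<1$ and bounded $\psi$. Thus the theorems also apply to bounded solutions of mixed local and nonlocal equations $\partial_tv-\Delta\phi(v)+(-\Delta)^s\psi(v)=0$ with continuous $\psi$.
\end{Remark}

\section{Stochastic equations}
Let $W=\sum_ke_kB^k$, where the $B^k$ are independent Brownian motions for a filtration satisfying the usual conditions. We assume that $e_k\in L^{\rho'}(D)$ for some $1\le\rho\le2$, and that
\begin{equation}\label{noise}
\sum_k\langle e_k,\varphi\rangle^2\le\Lambda\|\varphi\|_{L^\rho(D)}^2\quad\text{for all }\varphi\in L^\rho(D),
\qquad \eta=1-n\Big(1-\frac1\rho\Big)>0.
\end{equation}
There are three main examples.
\begin{itemize}
\item If $\sum_ke_k^2$ is bounded, then $\rho=1$ and $\eta=1$.
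\item For the covariance $|x-y|^{-\nu}$ with $0<\nu<\min\{2,n\}$, the Hardy-Littlewood-Sobolev inequality gives $\rho=2n/(2n-\nu)$ and $\eta=1-\nu/2$.
\item For space-time white noise with $n=1$, we have $\rho=2$ and $\eta=\frac12$.
\end{itemize}

\begin{Definition}
Let $v$ and $g$ be progressively measurable, with $v,\phi(v)\in L^1_{\loc}$ and $g\in L^2_{\loc}$ almost surely. We call $v$ a solution of \eqref{spde} if, for every $\varphi\in C_c^\infty(D\times(0,T))$, almost surely
\[
-\int\big(v\,\partial_t\varphi+\phi(v)\Delta\varphi\big)\,dz=\sum_k\int_0^T\langle e_k,g\varphi\rangle\,dB^k_t.
\]
\end{Definition}

No initial or boundary condition is prescribed. The usual variational solutions lie in $L^{m+1}$ and are solutions in this sense.

\begin{Theorem}[\textbf{Local boundedness}]\label{sbound}
Assume \eqref{G} and \eqref{noise}. Let $v$ be a solution of \eqref{spde} with $v\in L^{m+1}_{\loc}$ almost surely. Suppose that
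\[
|g|\le\Lambda(1+|v|)^\gamma,
\]
where $\gamma=1$ if $m>1$, and $0<\gamma<1$ if $m=1$. Then $v$ and $g$ are almost surely locally bounded.
\end{Theorem}

\begin{Theorem}[\textbf{Continuity}]\label{scont}
Assume \eqref{noise}, and let $v$ be a solution of \eqref{spde} such that $v$ and $g$ are almost surely locally bounded. Then the following hold almost surely, for suitable representatives.
\begin{enumerate}
\item[(i)] For \eqref{power}, $v$ is locally H\"older continuous, with an exponent depending only on $n,m,\eta$.
\item[(ii)] If $\phi$ is locally Lipschitz, then $\phi(v)$ is continuous. For \eqref{stefan}, it has locally a logarithmic modulus of continuity.
\end{enumerate}
\end{Theorem}

The proofs use a standard estimate for the stochastic convolution. We denote the heat kernel of $\R^n$ by $p_t$.

\begin{Lemma}\label{convolution}
Let $B\subset D$ be a ball, $2<q\le\infty$ and $0<\alpha<\eta-(n+2)/q$. Suppose that $g$ vanishes outside $B\times(0,T)$ and that $\|g\|_{L^q}\le K$ almost surely, where $K$ is a constant. Then
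\[
Z(x,t)=\sum_k\int_0^t\langle e_k,p_{t-s}(x-\cdot)g(\cdot,s)\rangle\,dB^k_s
\]
has a version with $\E[Z]_{\alpha;B\times(0,T)}^j\le C_jK^j$ for every $j\ge1$. It solves $dZ=\Delta Z\,dt+g\,dW$.
\end{Lemma}

\begin{proof}
Fix $\alpha<\alpha'<\eta-(n+2)/q$. Let $\frac1a=\frac12-\frac1q$, $\frac1b=\frac1\rho-\frac1q$ and $\ell=n(1-\frac1b)$. Then $\|p_t\|_{L^b}=Ct^{-\ell/2}$ and
\[
\|p_{t+s}(\cdot+y)-p_t\|_{L^b}\le C(|y|+s^{1/2})^{\alpha'}t^{-(\ell+\alpha')/2}.
\]
Since $(\ell+\alpha')/2<1/a$, the kernels of $Z$ at two points at parabolic distance $d$ differ by at most $Cd^{\alpha'}$ in $L^a_tL^b_x$. By the Burkholder-Davis-Gundy inequality, \eqref{noise} and H\"older's inequality, the $j$th moment of the corresponding increment of $Z$ is at most $C_j(Kd^{\alpha'})^j$. Kolmogorov's criterion gives the bound, and the stochastic Fubini theorem gives the equation.
\end{proof}

Suppose now that $v$ solves \eqref{spde} and that $g\in L^q_{\loc}$ almost surely for every $q<\infty$. Fix a cylinder $Q\Subset D\times(0,T)$ and $\alpha<\eta$, and take $q$ large. Multiply $g$ by $\chi_Q$, and stop it when its $L^q$ norm reaches $K$. On an event whose probability tends to one as $K\to\infty$, this does not change $g$ in $Q$. Subtract the equation for $Z$ from \eqref{spde} and use a countable dense set of test functions. We obtain, almost surely,
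\begin{equation}\label{pathwise}
\partial_t(v-Z)=\Delta(\phi(v)-Z)\quad\text{in }Q,\qquad [Z]_{\alpha;Q}<\infty.
\end{equation}

\begin{proof}[Proof of Theorem \ref{scont}]
Apply Theorems \ref{holder} and \ref{temp} to \eqref{pathwise}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sbound}]
We show that, for $q\ge m+1$, almost surely
\begin{equation}\label{boot}
v\in L^q_{\loc}\quad\text{implies}\quad v\in L^{q'}_{\loc}\text{ for every }q'<q/\gamma+m-1.
\end{equation}
The difference $q/\gamma+m-1-q$ is bounded below by a positive constant. Iteration of \eqref{boot} thus gives $v,g\in L^q_{\loc}$ for every $q<\infty$, and the theorem follows from \eqref{pathwise} and Theorem \ref{bound}.

Fix $Q_r=B\times(t_0,t_1)\Subset D\times(0,T)$. Replace $v$ and $g$ by zero after the time at which $\int_{t_0}^t\int_B(1+|v|)^q$ reaches a large constant. It suffices to prove the conclusion on the event that this does not happen before $t_1$. For $K=1,2,4,\dots$, let $g_K=g\chi_{\{|g|\le K\}}$.

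\textbf{Step 1.} We compare $v$ with a solution driven by $g_K$. Let $G$ be the kernel of $(1-\Delta)^{-1/2}$. The condition $\eta>0$ says that $G\in L^\rho(\R^n)$. For $h\in L^2(B)$, \eqref{noise} and Young's convolution inequality give
\[
\sum_k\|he_k\|_{H^{-1}(B)}^2\le C\int_{\R^n}\sum_k\langle e_k,hG(x-\cdot)\rangle^2\,dx
\le C\big\|G^\rho*|h|^\rho\big\|_{L^{2/\rho}}^{2/\rho}\le C\|h\|_{L^2(B)}^2.
\]
Consider the problem
\[
dw=\Delta\big(\phi(v+w)-\phi(v)\big)\,dt+(g_K-g)\,dW,\qquad w(t_0)=0,
\]
in the triple $L^{m+1}(B)\subset H^{-1}(B)\subset L^{m+1}(B)^*$. The drift is monotone and hemicontinuous. It is bounded by \eqref{G} and coercive by \eqref{coercive}. Hence there is a solution, and It\^o's formula holds for $\|w\|_{H^{-1}}^2$, see \cite[Theorems 4.2.4 and 4.2.5]{LR}. With $v_K=v+w$, that formula gives
\[
\E J_K\le C\,\E\int_{Q_r}|g-g_K|^2\,dz\le CK^{2-q/\gamma},
\quad\text{where}\quad J_K=\int_{Q_r}(\phi(v_K)-\phi(v))(v_K-v)\,dz.
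\]

\textbf{Step 2.} Let $Z_K$ be the stochastic convolution of $g_K\chi_{Q_r}$, let $\alpha=\eta/2$ and let $0<\eps<q/\gamma-2$. By Lemma \ref{convolution} and the Borel-Cantelli lemma, there is an almost surely finite $N$ such that, for all dyadic $K$,
\[
J_K\le NK^{2-q/\gamma+\eps},\qquad [Z_K]_{\alpha;Q_r}\le NK^{1+\eps}.
\]
By \eqref{coercive}, the functions $v_K$ are bounded in $L^{m+1}(Q_r)$. On the event under consideration, $v_K$ satisfies \eqref{pathwise} with $Z_K$. Theorem \ref{bound} gives $|v_K|\le N'K^{1+\eps}$ in $Q_{r/2}$, with a finite $N'\ge1$ independent of $K$.

By \eqref{coercive} again, the integrand of $J_K$ is at least $K^{m+1}$ at the points of $Q_{r/2}$ where $|v|\ge CN'K^{1+\eps}$. Therefore
\[
\big|\{|v|\ge CN'K^{1+\eps}\}\cap Q_{r/2}\big|\le NK^{-(q/\gamma+m-1-\eps)}.
\]
Since $\eps$ can be arbitrarily small, \eqref{boot} follows.
\end{proof}

\section{The H\"older exponent}
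In this section $\phi$ is given by \eqref{power} with $m>1$, and
\[
\Psi(v)=|v|^{(m-1)/2}v.
\]
The exponent $\beta_0=\beta_0(n,m)$ below comes from the unforced equation, see Lemma \ref{unforced}. It exceeds $\frac12$ when $n=1$.

\begin{Theorem}[\textbf{Sharp exponent}]\label{sharp}
Let $v$ be as in Theorem \ref{scont}. Almost surely, $\Psi(v)$ is locally H\"older continuous with every exponent $\beta<\min\{\eta,\beta_0\}$. In particular, for space-time white noise with $n=1$ this holds for every $\beta<\frac12$, and $v$ is H\"older continuous in $x$ with every exponent below $1/(m+1)$.
\end{Theorem}

\begin{Remark}\label{optimal}
Let $g=1$, and let the covariance be $|x-y|^{-\nu}$ with $0<\nu<n$, or white, in which case we put $\nu=n$. Set $\eta=1-\nu/2$, which may now be nonpositive. Test \eqref{spde} with a fixed bump function, rescaled parabolically to size $r$ about a rational point. The right-hand side is a centred Gaussian variable with standard deviation $cr^{n+\eta}$. The left-hand side is at most $Cr^n$ times the sum of the oscillations of $v$ and $\phi(v)$ on the support.

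It follows that, if $\eta\le0$, then almost surely $v$ is continuous in no open set. If $\eta>0$, then almost surely $\Psi(v)$ is not H\"older continuous with an exponent above $\eta$ in any open set. Indeed, such a set would contain a smaller open set in which $v$ vanishes identically or stays away from zero, and there $v$ and $\phi(v)$ would have the same exponent as $\Psi(v)$. Thus the threshold in Theorem \ref{sharp} is optimal for these noises whenever $\eta\le\beta_0$, and in particular for white noise.
\end{Remark}

The one-dimensional part of the next lemma is a gradient estimate in the spirit of Aronson \cite{A}. We include a proof because the solutions may change sign.

\begin{Lemma}\label{unforced}
There is $\beta_0=\beta_0(n,m)\in(0,1]$, with $\beta_0>\frac12$ if $n=1$, such that the following holds. Let $h>0$ and $|c|+h=1$, and let $\bar v$ be a comparison solution in $Q_{1/2}$ with $|\bar v-c|\le Lh$. Then $(\bar v-c)/h$ has a modulus of continuity in $Q_{1/4}$ that depends only on $n,m,L$, and
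\begin{equation}\label{space}
|\Psi(\bar v(x,t))-\Psi(\bar v(y,t))|\le C(n,m,L)\,h|x-y|^{\beta_0}\quad\text{in }Q_{1/4}.
\end{equation}
\end{Lemma}

\begin{proof}
If $h\le1/(2L+2)$, then $\frac12\le|\bar v|\le2$. In this case $\tilde v=(\bar v-c)/h$ solves
\[
\partial_t\tilde v=\operatorname{div}(m|c+h\tilde v|^{m-1}\nabla\tilde v).
\]
This equation is uniformly parabolic with uniformly smooth coefficients, so the claims follow from the classical interior estimates \cite{LSU}. If $h>1/(2L+2)$, they follow from Lemma \ref{known}(i), except for the bound $\beta_0>\frac12$.

Let $n=1$, and replace $\phi$ by $(v^2+\delta^2)^{(m-1)/2}v$. The corresponding solutions are smooth in the interior. With $a=\phi'(\bar v)$ and $p=\bar u_x$, we have $p_t=(ap_x)_x$, as well as $a\le C$ and $\bar u^2\le Ca$, uniformly in $\delta\le1$. Let $\xi$ be a cutoff function that vanishes near the parabolic boundary, and let $q\ge2$. Testing with $|p|^{q-2}p\,\xi^2$ gives
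\[
\sup_t\int|p|^q\xi^2\,dx+\int a|p|^{q-2}p_x^2\,\xi^2\,dz\le C\int_{\operatorname{supp}\xi}|p|^q\,dz.
\]
Write $|p|^{q+1}=\bar u_x|p|^{q-1}p$ and integrate by parts. Using $|\bar u|\le C\sqrt a$ and the preceding estimate, we obtain
\[
\int|p|^{q+1}\xi^2\,dz\le C\int\big(\sqrt a\,|p|^{q-1}|p_x|\xi^2+|p|^q\xi|\xi_x|\big)\,dz\le C\int_{\operatorname{supp}\xi}|p|^q\,dz.
\]
The usual energy estimate bounds $p$ locally in $L^2$. By induction, $p$ is locally bounded in $L^\infty_tL^q_x$ for every $q$, uniformly in $\delta$. In the limit $\delta\to0$, the function $\bar u$ is therefore H\"older continuous in $x$ with every exponent below one. Since $\Psi(\bar v)=|\bar u|^{(m+1)/(2m)}\operatorname{sign}\bar u$, any $\beta_0<(m+1)/(2m)$ is admissible.
\end{proof}

\begin{Lemma}\label{decay}
Let $0<\beta<\beta_0$. There are $\lambda,\delta\in(0,\frac14)$, depending only on $n,m,\alpha,\beta$, with the following property. Let $h>0$ and $|c|+h=1$. Let $v$ be a continuous solution of \eqref{eq} in $Q_1$ with
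\[
v(0,0)=c,\qquad |v-c|\le h,\qquad F(Q_1)\le\delta h.
\]
Define $h'>0$ and $\theta'$ by $\theta'=(|c|+h')^{m-1}$ and $h'\sqrt{\theta'}=\lambda^\beta h$. Then
\[
|v-c|\le h'\quad\text{in }Q'=B_\lambda\times(-\lambda^2/\theta',0).
\]
\end{Lemma}

\begin{proof}
We have $\lambda^\beta h\le h'\le h$, and so $(|c|+h')^{(m+1)/2}=(1+|c|/h')\lambda^\beta h\ge\lambda^\beta$. Hence $\lambda^2/\theta'\le\lambda^{4/(m+1)}$, and $Q'\subset Q_{1/4}$ for small $\lambda$.

\textbf{Step 1.} The function $(v-c)/h$ solves \eqref{eq} with forcing $Y/h$, $Z/h$ and with nonlinearity
\[
\tilde\phi(a)=(\phi(c+ha)-\phi(c))/h.
\]
Together with the limit $a\mapsto ma$ at $h=0$, these nonlinearities form a family of increasing bijections of $\R$ that is compact in $C^1_{\loc}$. Hence \eqref{B} holds with $\vartheta=1$ and with $L,\Lambda$ depending only on $m$, and the inverses are locally equicontinuous.

Apply Lemma \ref{compare} and return to the original variables. This gives a comparison solution $\bar v$ in $Q_{1/2}$ with $|\bar v-c|\le Lh$. By Lemmas \ref{unforced} and \ref{osclemma}, the functions $\tilde\phi((v-c)/h)$ and $\tilde\phi((\bar v-c)/h)$ have a uniform modulus of continuity in $Q_{1/4}$. Their distance in $L^2$ is at most $C\sqrt\delta$. Once $\lambda$ is fixed, we can therefore choose $\delta$ so that
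\begin{equation}\label{close}
|v-\bar v|\le\lambda^\beta h/4\le h'/4\quad\text{in }\overline{Q_{1/4}}.
\end{equation}

\textbf{Step 2.} Let $0<\eps\le\frac14$. If $|a-c|\le h'$ and $|b-a|=\eps h'$, then $|a|+|b|\ge\eps(|c|+h')/3$. Consequently,
\[
|\Psi(a)-\Psi(b)|\ge C^{-1}\eps^{(m+1)/2}h'\sqrt{\theta'}=C^{-1}\eps^{(m+1)/2}\lambda^\beta h.
\]
For $\lambda$ small in terms of $\eps$, this exceeds the bound $Ch\lambda^{\beta_0}$ from \eqref{space}. Since $\Psi$ is increasing, we obtain, for $-\lambda^2/\theta'<t\le0$,
\begin{equation}\label{slice}
|\bar v(0,t)-c|\le h'\quad\text{implies}\quad|\bar v(x,t)-\bar v(0,t)|\le\eps h'\text{ for }x\in B_\lambda.
\end{equation}
Choose $0\le\psi\in C_c^\infty(B_\lambda)$ with $\int\psi=1$ and $\int|\Delta\psi|\le C\lambda^{-2}$. At times when $|\bar v(0,t)-c|\le h'$, the equation and \eqref{slice} give
\[
\Big|\frac d{dt}\int\bar v\psi\,dx\Big|=\Big|\int\big(\bar u(x,t)-\bar u(0,t)\big)\Delta\psi\,dx\Big|\le C\lambda^{-2}\theta'\eps h'.
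\]
By \eqref{close}, $|\bar v(0,0)-c|\le h'/4$. Going backward from $t=0$, we see that as long as $|\bar v(0,t)-c|\le h'$ and $t>-\lambda^2/\theta'$, we in fact have
\[
|\bar v(0,t)-c|\le h'/4+C\eps h'.
\]
Fix $\eps$ with $C\eps\le\frac14$, then $\lambda$, and then $\delta$. By continuity, $|\bar v(0,t)-c|\le h'/2$ on the whole time interval. Now \eqref{slice} and \eqref{close} give the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Fix $\beta<\min\{\eta,\beta_0\}$ and $\eps>0$ with $\alpha=\beta+2\eps<\eta$. Let $Q\Subset D\times(0,T)$ be a cylinder. As before, we may assume that $g$ is bounded by a constant and vanishes outside $Q$.

\textbf{Step 1.} For $\theta=2^j$, $j\in\mathbb Z$, define $Z_\theta$ as in Lemma \ref{convolution}, with $p_{\theta(t-s)}$ in place of $p_{t-s}$. Then $v$ solves \eqref{eq} in $Q$ with $Z=Z_\theta$ and $Y=\theta Z_\theta$. The field $\sqrt\theta Z_\theta(x,t/\theta)$ is the stochastic convolution of $g(x,t/\theta)$ with respect to the Brownian motions $\sqrt\theta B^k_{t/\theta}$. Lemma \ref{convolution} bounds the moments of its H\"older seminorm, uniformly in $\theta\le1$. By the Borel-Cantelli lemma, almost surely there is for every $\Theta<\infty$ a finite $N$ such that
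\begin{equation}\label{Ztheta}
|Z_\theta(x,t)-Z_\theta(y,s)|\le N\theta^{-1/2-\eps}\big(|x-y|+(\theta|t-s|)^{1/2}\big)^\alpha
\end{equation}
in $Q$, for all dyadic $\theta\le\Theta$. From now on the sample is fixed.

\textbf{Step 2.} Let $h_0=1+2\sup_Q|v|$ and $\Theta=(2h_0)^{m-1}$. Let $z_0=(x_0,t_0)$ lie in a fixed compact subset of $Q$, and put $c=v(z_0)$. For a small $r_0\le1$, set $K=h_0(|c|+h_0)^{(m-1)/2}r_0^{-\beta}$. For $0<r\le r_0$, define $h=h(r)>0$ and $\theta=\theta(r)$ by
\[
\theta=(|c|+h)^{m-1},\qquad h\sqrt\theta=Kr^\beta.
\]
Then $h(r_0)=h_0$, and $r^2\le(Kr^\beta)^{2(m-1)/(m+1)}\le\theta\le\Theta$. We claim that
\begin{equation}\label{induction}
|v-c|\le h(r)\quad\text{in }B_r(x_0)\times(t_0-r^2/\theta(r),t_0),\qquad r=\lambda^jr_0.
\end{equation}
This is clear for $j=0$. Suppose that it holds for $r$, and let $A=|c|+h$. The function $A^{-1}v(x_0+rx,t_0+r^2t/\theta)$ solves \eqref{eq} in $Q_1$ with the same $\phi$. We represent its forcing by means of $Z_{\theta_*}$, where $\theta_*$ is dyadic and $\theta/2<\theta_*\le\theta$. By \eqref{Ztheta},
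\[
\frac{F(Q_1)}{h/A}\le\frac{CN\theta^{-1/2-\eps}r^\alpha}{h}=\frac{CN\theta^{-\eps}r^{2\eps}}{K}\le CNr_0^\beta.
\]
This is at most $\delta$ if $r_0$ is small, independently of $z_0$. Lemma \ref{decay}, applied with $c/A$ and $h/A$, gives \eqref{induction} for $\lambda r$.

Finally, \eqref{induction} implies
\[
|\Psi(v)-\Psi(c)|\le Ch\sqrt\theta=CKr^\beta\quad\text{in }B_r(x_0)\times(t_0-r^2/\Theta,t_0).
\]
Since $K$ is bounded independently of $z_0$, this proves the H\"older estimate for $\Psi(v)$. The assertion about $v$ follows because $\Psi^{-1}$ is H\"older continuous with exponent $2/(m+1)$.
\end{proof}

\end{document}
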